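# The sharp rate of the semiclassical limit for mixed states with BV forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Figalli, Ligabò and Paul proved by compactness that the Husimi functions of suitably mixed states converge weakly to the solution of the Liouville equation, when the potential is the sum of a repulsive Coulomb term and a bounded, locally Lipschitz term with $BV$ gradient. We prove the rate $|\log\varepsilon|^{-2}$ and show that it is optimal for $BV$ forces in every dimension $n\ge2$. We also remove the Lipschitz, growth and energy assumptions, allow arbitrary singularities up to the classical blow-up time, and obtain trace norm convergence for Töplitz data. The main tool is a sharp stability estimate for Newton's equation with a $BV$ force.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^n$ be open, and assume
$$U\in L^\infty_{\rm loc}(\Omega),\qquad \nabla U\in BV_{\rm loc}(\Omega). \tag{H}$$
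Nothing is assumed near $\partial\Omega$ or at infinity. Let $H_\varepsilon$ be any self-adjoint operator on $L^2(\mathbb R^n)$ whose domain contains $C_c^\infty(\Omega)$ and which acts there as $-\frac{\varepsilon^2}2\Delta+U$. A *state* is an operator $\rho_0\ge0$ of trace one. It evolves by $\rho_t=e^{-itH_\varepsilon/\varepsilon}\rho_0e^{itH_\varepsilon/\varepsilon}$.

Write $z=(x,p)$ and $G_\varepsilon(z)=(\pi\varepsilon)^{-n}e^{-|z|^2/\varepsilon}$. The Wigner and Husimi functions are
$$W\rho(z)=(2\pi)^{-n}\int\rho(x+\tfrac\varepsilon2y,x-\tfrac\varepsilon2y)e^{-ip\cdot y}\,dy,\qquad \widetilde W\rho=W\rho*G_\varepsilon .$$
The Töplitz operator $\mathrm{Op}(\omega)$ is the mixture of Gaussian coherent states with weight $\omega$, so that $W\mathrm{Op}(\omega)=\omega*G_\varepsilon$. We use the following standard facts.

- The Husimi function of a state is a probability density. It is at most $K$ if $\rho\le K(2\pi\varepsilon)^n$.
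- $\|A\|_{HS}^2=(2\pi\varepsilon)^n\|WA\|_2^2$ and $\|\widetilde WA\|_1\le\|A\|_{\rm tr}$.
- $\mathrm{Op}(\omega)\le(2\pi\varepsilon)^n\|\omega\|_\infty$ and $\|\mathrm{Op}(\omega)\|_{\rm tr}\le\|\omega\|_1$.

Let $\mathbf b=(p,-\nabla U)$. Bounded, nonnegative, compactly supported solutions of $\partial_t\omega+\mathbf b\cdot\nabla\omega=0$ in $\Omega\times\mathbb R^n$ are determined by their initial data [2, 7]. Hence, by [3, §§4–5], $\mathbf b$ has a maximal regular flow $\Phi_t(z)$, $0\le t<T^*(z)$, with these properties.

- **(F1)** For a.e. $z\in\Omega\times\mathbb R^n$, the curve $\Phi_t(z)$ is a locally absolutely continuous solution of $\dot\gamma=\mathbf b(\gamma)$, $\gamma(0)=z$. If $T^*(z)<\infty$, it is contained in no compact subset of $\Omega\times\mathbb R^n$.
- **(F2)** $(\Phi_t)_\#(1_{\{T^*>t\}}dz)\le dz$.
- **(F3)** Any other measurable family of solutions in $\Omega\times\mathbb R^n$ obeying such a compression bound agrees a.e. with $\Phi$.

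We sometimes add a barrier condition:

**(B)** $U$ is bounded below, and the closure in $\mathbb R^n$ of each set $\{x\in\Omega:U(x)\le E\}$ lies in $\Omega$.

Under (B), $T^*=\infty$ a.e. (Lemma 5).

For finite measures and $0<r\le1$, put
$$d_r(\mu,\nu)=\sup\Big\{\int\varphi\,d(\mu-\nu):\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1/r\Big\},\qquad d=d_1 .$$
Then $d\le d_r\le d/r$. On probability measures, $d$ metrizes weak convergence and equals the optimal transport cost for $\min(2,|z-z'|)$.

### 1.2 Previous results

For $C^{1,1}$ potentials the limit is classical [17], and Golse and Paul obtained rates of order $\sqrt\varepsilon$ [13]. Athanassoulis and Paul [5] proved strong convergence for certain potentials of type $C^{1,a}$.

For general $BV$ forces, the best results I know are those of Ambrosio, Figalli, Friesecke, Giannoulis and Paul [4] for random families of pure states, and of Figalli, Ligabò and Paul [12, Theorem 2.1] for mixed states. The latter assumes:

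- $U=U_b+U_s$, where $U_s$ is a repulsive Coulomb potential and $U_b$ is bounded, with $\nabla U_b\in BV_{\rm loc}$ and $|\nabla U_b|\le C(1+|x|)$;
- $\rho_0^\varepsilon\le C\varepsilon^n$ and $\operatorname{tr}(H_\varepsilon\rho_0^\varepsilon H_\varepsilon)\le C$;
- $\widetilde W\rho_0^\varepsilon\to\omega_0$ weakly.

Its conclusion is $\sup_{t\le T}d(\widetilde W\rho^\varepsilon_t,(\Phi_t)_\#\omega_0)\to0$. These potentials satisfy (H) and (B), with $\Omega$ the complement of the collision set. Neither [4] nor [12] gives a rate, and I know of none in this generality.

### 1.3 New results

The main case below is $s=1$, where $\|D^2U\|_{L^1}$ means total variation. If $U\in W^{2,s}_{\rm loc}(\Omega)$ for some $1<s<\infty$, that value of $s$ may be used instead.

**Theorem 1 (rate).** Assume (H). Fix $T>0$, an open set $\Omega'\Subset\Omega$ and a compact set $\mathcal K\subset\Omega'\times\mathbb R^n$. Let
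$$\mathcal G=\{z:\ T^*(z)>T,\ \Phi_t(z)\in\mathcal K\text{ for }0\le t\le T\}.$$
Let $K\ge1$, let $\rho_0\le K(2\pi\varepsilon)^n$ be a state, and let $\omega_0\le K$ be a probability density. If
$$\varepsilon^{1/(2n+1)}+d(\widetilde W\rho_0,\omega_0)\le\theta\le\tfrac12,$$
then, with $r=\theta^{1/8}$,
$$\sup_{0\le t\le T}d_r\big(\widetilde W\rho_t,(\Phi_t)_\#(1_{\mathcal G}\omega_0)\big)\le\frac{CK}{|\log\theta|^{2s}}+\int_{\mathcal G^c}\omega_0 .$$
The constant depends only on $n,s,T,\mathcal K,\Omega'$ and a bound for $\|U\|_{L^\infty(\Omega')}+\|D^2U\|_{L^s(\Omega')}$.

If (B) holds and $\omega_0$ has compact support in $\Omega\times\mathbb R^n$, the last term vanishes for suitable $\mathcal K$. If the initial error is at most a positive power of $\varepsilon$, the error on $[0,T]$ is then $O(K|\log\varepsilon|^{-2})$.

**Corollary 2 (convergence).** Assume (H). Let $\rho_0^\varepsilon$ be states whose Husimi functions converge weakly to a probability measure $\mu_0$, and suppose
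$$\lim_{K\to\infty}\limsup_{\varepsilon\to0}\operatorname{tr}\big(\rho_0^\varepsilon-K(2\pi\varepsilon)^n\big)_+=0. \tag{1}$$
Then $\mu_0$ is absolutely continuous. If it is concentrated on $\{z\in\Omega\times\mathbb R^n:T^*(z)>T\}$, then
$$\sup_{t\le T}d(\widetilde W\rho_t^\varepsilon,(\Phi_t)_\#\mu_0)\to0.$$

This contains the convergence theorem of [12]. It needs no energy bound and no pointwise bound on the force. Condition (1) holds, for example, if $W\rho_0^\varepsilon$ is merely bounded in $L^2$. Attractive singularities are allowed. For fixed Coulomb centres of either sign in $\mathbb R^3$, the conclusion holds for every $T$ (Lemma 5).

**Corollary 3 (strong convergence).** Assume (H) and (B). Let $\omega_0$ be a probability density on $\Omega\times\mathbb R^n$, and let $\omega_t=(\Phi_t)_\#\omega_0$. If $\|\rho_0^\varepsilon-\mathrm{Op}(\omega_0)\|_{\rm tr}\to0$, then
$$\sup_{t\le T}\|\rho_t^\varepsilon-\mathrm{Op}(\omega_t)\|_{\rm tr}\to0.$$
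If $\omega_0$ is Lipschitz with compact support in $\Omega\times\mathbb R^n$ and $\rho_0^\varepsilon=\mathrm{Op}(\omega_0)$, then for small $\varepsilon$
$$\sup_{t\le T}\Big(\|\rho_t^\varepsilon-\mathrm{Op}(\omega_t)\|_{\rm tr}+\|W\rho_t^\varepsilon-\omega_t\|_2\Big)\le C|\log\varepsilon|^{-s}.$$

For the lower bounds take $\Omega=\mathbb R^n$. Let $\mathcal U$ be the class of potentials with $\|U\|_\infty+\sup_x|D^2U|(B(x,1))\le\Lambda$. Define
$$\mathrm{Err}_\varepsilon(U)=\sup_{\rho_0}\ \sup_{0\le t\le1}d\big(\widetilde W\rho_t,(\Phi_t)_\#\widetilde W\rho_0\big),$$
where $\rho_0$ ranges over the states with $\rho_0\le K_0(2\pi\varepsilon)^n$ and $\int_{|z|>4}\widetilde W\rho_0\le\varepsilon^{1/7}$.

**Theorem 4 (optimality).** Let $n\ge2$, and fix $\Lambda$ and $K_0$ large enough.

(a) For all small $\varepsilon$,
$$c|\log\varepsilon|^{-2}\le\sup_{U\in\mathcal U}\mathrm{Err}_\varepsilon(U)\le C|\log\varepsilon|^{-2}.$$

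(b) For every positive function $\beta(\varepsilon)\to0$, there is a single $U\in\mathcal U$ with $\mathrm{Err}_\varepsilon(U)\ge\beta(\varepsilon)|\log\varepsilon|^{-2}$ along a sequence $\varepsilon\to0$.

(c) There is a globally Lipschitz $U\in\mathcal U$ with $\mathrm{Err}_\varepsilon(U)\ge c|\log\varepsilon|^{-7}$ along a sequence $\varepsilon\to0$.

Thus no algebraic rate holds even for the potentials of [12]. I do not determine the best exponent for a fixed Lipschitz potential. Optimality is not claimed for $s>1$ or for Corollary 3.

### 1.4 Method and credits

We represent almost all of the quantum evolution by approximate Newtonian trajectories, and compare them with exact ones.

Logarithmic stability for $W^{1,s}$ fields, $s>1$, is due to Crippa and De Lellis [10]. For general $BV$ fields, Huysmans and Said [14] give tower-type bounds, and the exponential mixing bound is false [8]. Our estimate therefore has to use the second-order structure.

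Weighting $x$ and $p$ differently appears in [6, 15], and integrating in time before taking a maximal function is in the spirit of [9]. Yang [18] proved a covering lemma for tubes along a flow. The example in Section 7 is a soft billiard in the tradition of [11, 16].

## 2. The classical flow

Let $h=|p|^2/2+U$ and $\iota(x,p)=(x,-p)$.

**Lemma 5.**

(a) For each $t$, $h\circ\Phi_t=h$ a.e. on $\{T^*>t\}$.

(b) Under (B), $T^*=\infty$ a.e. Almost all trajectories starting in a given compact subset of $\Omega\times\mathbb R^n$ stay in another such compact set for $t\le T$. Moreover, $\Phi_t$ preserves Lebesgue measure and has inverse $\iota\Phi_t\iota$.

(c) Let $n=3$ and $U=U_b+\sum_{j=1}^MZ_j/|x-a_j|$, with $Z_j\in\mathbb R$, $U_b$ bounded and $\nabla U_b\in BV_{\rm loc}$. Then $T^*=\infty$ a.e. for $\Omega=\mathbb R^3\setminus\{a_1,\dots,a_M\}$.

*Proof.* (a) Let $U_\sigma$ be a mollification of $U$. Along a trajectory $(X,P)$, the derivative of $|P|^2/2+U_\sigma(X)$ is $P\cdot(\nabla U_\sigma-\nabla U)(X)$. Restrict to the trajectories that stay in a given compact set, and pass to the limit in $L^1$ using (F2).

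(b) Apply (a) at rational times. It bounds $|P|$ and confines $X$ to a bounded part of the closure of a sublevel set of $U$. With (F1), this gives the first two claims.

Let $\omega\ge0$ be bounded and compactly supported. Then $t'\mapsto(\iota\Phi_{t-t'})_\#\omega$ solves the Liouville equation, so by uniqueness it equals $(\Phi_{t'}\iota\Phi_t)_\#\omega$. Taking $t'=t$ and varying $\omega$ shows that $\iota\Phi_t$ is a.e. an involution. An involution satisfying (F2) preserves measure.

(c) Take initial points in a compact set on which $|h|\le E$, and times $t<\min(T,T^*)$. The speed is bounded away from the centres, so $X$ stays in a ball $B$. Let $D(x)=\min_j|x-a_j|$. Polar coordinates give $\int_{\{p:|h|\le E\}}|p|\,dp\le C(1+1/D)$. By (a) and (F2),
$$\iint\Big|\frac d{dt}\log D(X)\Big|\,dt\,dz\le CT\int_B\frac{1+1/D}{D}\,dx<\infty .$$
So almost every trajectory stays in a compact subset of $\Omega\times\mathbb R^3$, and (F1) applies. ∎

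## 3. Stability for Newton's equation

Let $F\in BV(\mathbb R^n;\mathbb R^n)$, with $DF\in L^s$ if $s>1$. For an absolutely continuous curve $\gamma=(X,P)$ on $[0,\zeta]$, set
$$\operatorname{def}(\gamma)=\int_0^\zeta\big(|\dot X-P|+|\dot P-F(X)|\big)\,dt .$$

**Proposition 6.** On a space with a finite measure $\mathbb P$, let $\zeta\in(0,T]$ be measurable. Let $\gamma,\gamma'$ be measurable families of absolutely continuous curves $[0,\zeta]\to\mathbb R^n\times\overline B_R$. Suppose that for each $t$ the images of $\mathbb P|_{\{\zeta>t\}}$ under $\gamma(t)$ and $\gamma'(t)$ are at most $K\,dz$, and that
$$\int\Big(\min(1,|\gamma(0)-\gamma'(0)|)+\operatorname{def}(\gamma)+\operatorname{def}(\gamma')\Big)d\mathbb P\le\alpha .$$
Then, for $0<\delta\le\delta_0(T)$,
$$\mathbb P\Big(\max_{[0,\zeta]}|\gamma-\gamma'|>\sqrt\delta\Big)\le\frac{CK}{|\log\delta|^{2s}}+\frac{2\alpha}\delta .$$
Here $C$ depends only on $n,s,R,T$ and a bound for $\|DF\|_{L^s}$.

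*Proof.* Let $\mu=|DF|$, $A_r(x)=r^{-n}\mu(B(x,r))$ and $\mathcal R=\{2^k\delta:k\ge0\}$. Let $F_r(x)$ be the mean of $F$ over $B(x,r)$.

Poincaré's inequality gives $|F_r(y)-F_{2r}(x)|\le CrA_{2r}(x)$ when $|x-y|\le r$. By telescoping, if $\varrho\in\mathcal R$ and $|x-y|\le\varrho$, then
$$|F_\delta(x)-F_\delta(y)|\le C_n\sum_{r\in\mathcal R,\ r\le2\varrho}r\big(A_r(x)+A_r(y)\big). \tag{2}$$
Put $c_*=1/(32C_n)$.

For $0<\tau\le1$, let $|z|_\tau=\max(|x|,\tau|p|)$. A *$\tau$-path* is an absolutely continuous curve $(X,P)$ on a compact interval of length at most $\tau$, with $|P|\le R$ and
$$\int\big(|\dot X-P|+\tau|\dot P-F_\delta(X)|\big)\,dt\le\delta .$$
Call it *good* if
$$M(\gamma):=\sup_{r\in\mathcal R}\int A_r(X(t))\,dt\le c_*/\tau .$$

**Step 1. Two good $\tau$-paths on the same interval satisfy**
$$\max|\gamma-\gamma'|_\tau\le4\min|\gamma-\gamma'|_\tau+9\delta. \tag{3}$$

Let $D$ be the maximum and $D_0$ the minimum. Choose $\varrho\in\mathcal R$ with $D\le\varrho\le2(D+\delta)$. By (2),
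$$\tau\int|F_\delta(X)-F_\delta(X')|\,dt\le8C_nc_*\varrho\le(D+\delta)/2 .$$
Integrating from a time at which the minimum is attained, we get successively
$$\tau|P-P'|\le D_0+2\delta+\tfrac12(D+\delta),\qquad |X-X'|\le2D_0+4\delta+\tfrac12(D+\delta).$$
This proves (3).

**Step 2. The initial points of all $\tau$-paths that are not good lie in a Borel set $E_\tau$ with $|E_\tau|\le C\tau^{2s}$.**

For each such point $z$, choose a path that is not good and starts from $z$ at time $0$. Since $A_r\le\mu(\mathbb R^n)r^{-n}$, the function $t\mapsto M(\gamma|_{[0,t]})$ is continuous. Stop the path at a time $t_z$ where this function equals $c_*/\tau$. The stopped path $\gamma_z=(X_z,P_z)$ is good, and the supremum defining $M$ is attained at some $r_z\in\mathcal R$:
$$\int_0^{t_z}\mu\big(B(X_z(t),r_z)\big)\,dt=c_*r_z^n/\tau. \tag{4}$$
In particular, the radii $r_z$ are bounded.

Vitali's lemma gives countably many points $z_i$ such that the $|\cdot|_\tau$-balls with centres $z_i$ and radii $9r_i$ are disjoint, while those with radii $45r_i$ cover all the points $z$. Let $E_\tau$ be the union of the larger balls, intersected with $\{|p|\le R\}$. Then
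$$|E_\tau|\le C\sum_ir_i^n\min(r_i/\tau,R)^n. \tag{5}$$

The tubes
$$\mathcal T_i=\{(t,x,p):\ 0\le t\le t_i,\ |(x,p)-\gamma_i(t)|_\tau<r_i,\ |p|\le R\}$$
are disjoint. Indeed, if two of them meet at time $t$, then (3) on $[0,t]$ gives
$$|z_i-z_j|_\tau\le4(r_i+r_j)+9\delta<9(r_i+r_j),$$
contradicting the disjointness of the balls.

Let $\mu_1=\mu$, and let $\mu_s=|DF|^sdx$ for $s>1$. By (4) and Hölder's inequality,
$$\int_0^{t_i}\mu_s\big(B(X_i(t),r_i)\big)\,dt\ge c\,r_i^n\tau^{1-2s}.$$
Since $|P_i|\le R$, each $p$-section of $\mathcal T_i$ has volume at least $c\min(r_i/\tau,R)^n$. Measuring the disjoint tubes with $dt\otimes\mu_s\otimes dp$ gives
$$c\,\tau^{1-2s}\sum_ir_i^n\min(r_i/\tau,R)^n\le\tau\,\mu_s(\mathbb R^n)\,|B_R| .$$
Together with (5), this proves the claim.

**Step 3. Counting bad time intervals.**

Let $N=\lfloor\frac1{20}\log_2(1/\delta)\rfloor$, and take $\delta$ so small that $N\ge\max(1,T)$. Divide $[0,T]$ into $N$ equal intervals, and consider these together with all their dyadic subintervals. Their lengths are $\tau_k=2^{-k}T/N$, $k\ge0$.

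Call such an interval $I=[a,a+\tau]$ *marked* if $a<\zeta$ and at least one of the two curves satisfies
$$\gamma(a)\in E_\tau\qquad\text{or}\qquad\tau\int_{I\cap[0,\zeta]}|F-F_\delta|(X)\,dt>\delta/2 .$$
The first event has measure at most $CK\tau^{2s}$, by Step 2.

On the second event, Hölder's inequality gives $\int_{I\cap[0,\zeta]}|F-F_\delta|^s(X)\,dt\ge c\,\delta^s\tau^{1-2s}$. The $\mathbb P$-integral of the left side is at most $CK\tau\delta^s$, because $\|F-F_\delta\|_{L^s}\le C\delta$. So this event also has measure at most $CK\tau^{2s}$.

The total number $\mathcal N$ of marked intervals therefore satisfies
$$\int\mathcal N\,d\mathbb P\le CK\sum_{k\ge0}\frac T{\tau_k}\tau_k^{2s}\le CKN^{1-2s}.$$
Hence, outside a set of measure at most $CKN^{-2s}+2\alpha/\delta$,
$$\mathcal N\le N,\qquad|\gamma(0)-\gamma'(0)|+\operatorname{def}(\gamma)+\operatorname{def}(\gamma')\le\delta/2. \tag{6}$$

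**Step 4. Iteration.**

Fix a pair of curves satisfying (6), and put $e_\tau(t)=|\gamma(t)-\gamma'(t)|_\tau+3\delta$. For a dyadic interval $I=[a,a+\tau]$ with $a<\zeta$, let $\nu(I)$ count its marked dyadic subintervals, including $I$ itself. We prove by induction on $\nu(I)$ that
$$\max_{I\cap[0,\zeta]}e_\tau\le4\cdot8^{\nu(I)}e_\tau(a). \tag{7}$$

If $I$ is not marked, both curves restrict to $\tau$-paths on $I\cap[0,\zeta]$. These start outside $E_\tau$, so they are good, and (3) gives (7).

If $I$ is marked, apply the induction hypothesis to its halves $I_1,I_2$, omitting $I_2$ if it starts at or after $\zeta$. Since $e_{\tau/2}\le e_\tau\le2e_{\tau/2}$, the resulting factor is at most
$$2\cdot16\cdot8^{\nu(I_1)+\nu(I_2)}=4\cdot8^{\nu(I)}.$$
This proves (7).

Applying (7) to the $N$ initial intervals gives
$$\max_{[0,\zeta]}|\gamma-\gamma'|\le\frac{2N}T\,4^N8^N\cdot4\delta\le\frac{8N}T\,\delta^{3/4},$$
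which is at most $\sqrt\delta$ for small $\delta$. ∎

## 4. An approximate Liouville equation

We use compactly supported wave packets that are much narrower than $\sqrt\varepsilon$. Fix a real even function $\chi\in C_c^\infty(B_1)$ with $\|\chi\|_2=1$. Set
$$\kappa=\varepsilon^{1/(2n+1)},\qquad\sigma=\varepsilon/\kappa,\qquad\chi_\sigma=\sigma^{-n/2}\chi(\cdot/\sigma),\qquad\phi_z(y)=\chi_\sigma(y-x)e^{ip\cdot y/\varepsilon}.$$
Define
$$f_t(z)=(2\pi\varepsilon)^{-n}\langle\phi_z,\rho_t\phi_z\rangle,\qquad U_\sigma=U*\chi_\sigma^2,\qquad\mathbf b_\sigma=(p,-\nabla U_\sigma).$$
Scalar products are linear in the second argument.

**Lemma 7.** Let $O=O_x\times B_R$ with $O_x\Subset\Omega'\Subset\Omega$, and let $\rho_0\le K(2\pi\varepsilon)^n$ be a state. For small $\varepsilon$ and all $t\in\mathbb R$, $f_t$ is a probability density with $f_t\le K$ and
$$d(f_t,\widetilde W\rho_t)\le C\kappa. \tag{8}$$
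Near $\overline O$, the function $f$ is $C^1$ in $(t,z)$, and
$$\partial_tf+\mathbf b_\sigma\cdot\nabla f=\operatorname{div}_xJ+S,\qquad\|J_t\|_{L^1}\le C\kappa,\qquad\|S_t\|_{L^1(O)}\le CK\kappa. \tag{9}$$
All $z$-derivatives of $f$ and $J$ are continuous in $(t,z)$. The constant depends on $U$ only through $\|U\|_{L^\infty(\Omega')}+|D^2U|(\Omega')$.

*Proof.* The bound $f_t\le K$ follows from unitarity. Plancherel's theorem gives
$$(2\pi\varepsilon)^{-n}\int|\phi_z\rangle\langle\phi_z|\,dz=\|\chi_\sigma\|_2^2\,\mathrm{Id}, \tag{10}$$
and the same identity holds for any other window. Hence $\int f_t=1$.

By Moyal's identity, $f_t=W\rho_t*W\chi_\sigma$. Therefore
$$f_t*G_\varepsilon*G_\varepsilon=\widetilde W\rho_t*\widetilde W\chi_\sigma .$$
Both $G_\varepsilon*G_\varepsilon$ and $\widetilde W\chi_\sigma$ are probability densities with first moment at most $C(\sqrt\varepsilon+\sigma+\varepsilon/\sigma)\le C\kappa$. This proves (8).

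The map $z\mapsto\phi_z$ is smooth into $L^2$. Near $\overline O$ we have $\phi_z\in C_c^\infty(\Omega)$, and $z\mapsto H_\varepsilon\phi_z$ is continuous. This gives the regularity of $f$, together with
$$(\partial_t+\mathbf b_\sigma\cdot\nabla)f=2(2\pi\varepsilon)^{-n}\operatorname{Re}\big\langle\phi_z,\rho_t\big(\tfrac i\varepsilon H_\varepsilon+\mathbf b_\sigma\cdot\nabla_z\big)\phi_z\big\rangle .$$
A direct computation shows that
$$\big(\tfrac i\varepsilon H_\varepsilon+\mathbf b_\sigma\cdot\nabla_z\big)\phi_z=i\lambda(z)\phi_z-\tfrac{i\varepsilon}2\Delta_x\phi_z+\tfrac i\varepsilon w_x\phi_z,$$
where $\lambda(z)$ is real and
$$w_x(y)=U(y)-U_\sigma(x)-\nabla U_\sigma(x)\cdot(y-x).$$

The first term contributes nothing. The second contributes $\operatorname{div}_xJ$, where
$$J=\varepsilon(2\pi\varepsilon)^{-n}\operatorname{Im}\langle\phi_z,\rho_t\nabla_x\phi_z\rangle .$$
By Cauchy–Schwarz and (10) for the windows $\partial_k\chi_\sigma$, we have $\|J_t\|_1\le C\varepsilon/\sigma=C\kappa$.

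The third term defines $S$, and $|S|\le2K\varepsilon^{-1}\|w_x\phi_z\|_2$. On $B(x,\sigma)$ we have $|w_x|\le C\|U\|_{L^\infty(\Omega')}$. Both $w_x$ and $\nabla w_x$ have mean zero for the weight $\chi_\sigma^2(\cdot-x)$.

Let $q=1+1/n$ and $A(x)=\sigma^{-n}|D^2U|(B(x,\sigma))$. The Sobolev and Poincaré inequalities give
$$\Big(\sigma^{-n}\int_{B(x,\sigma)}|w_x|^q\Big)^{1/q}\le C\sigma^2A(x).$$
Since $q\le2$ and $w_x$ is bounded,
$$\|w_x\phi_z\|_2\le C(\sigma^2A(x))^{q/2}\le C\sigma^q(1+A(x)).$$
Finally, $\int_{O_x}A\le C|D^2U|(\Omega')$ and $\sigma^q/\varepsilon=\kappa$. This proves (9). ∎

## 5. Proof of Theorem 1

The left side is at most $2$, so we may assume that $\theta$ is small. Note that $\kappa\le\theta$. Choose an open set $O=O_x\times B_R\supset\mathcal K$ with $O_x\Subset\Omega'$. Let $F=-\nabla(\xi U)$, where $\xi\in C_c^\infty(\Omega')$ equals $1$ near $\overline{O_x}$. By interior interpolation, $\|DF\|_{L^s}$ is controlled by the quantities listed in the theorem.

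**Quantum trajectories.** Put $u=f+\kappa$ and $\mathbf v=\mathbf b_\sigma-(J/u,0)$. Near $\overline O$, the field $\mathbf v$ is smooth in $z$, and
$$\partial_tu+\operatorname{div}(\mathbf vu)=S .$$
For $z\in O$, let $Y_t(z)$ be its flow and $j_t(z)$ its Jacobian. Let $\zeta(z)$ be the smaller of $T$ and the first time at which $Y_t(z)$ reaches $\partial O$.

The function $m_t=u_t(Y_t)j_t$ satisfies $\dot m_t=S_t(Y_t)j_t$. Define
$$m_*(z)=\min\Big(f_0(z),\ \min_{t\le\zeta(z)}m_t(z)\Big).$$
Then $0\le f_0-m_*\le\int_0^\zeta|S_t(Y_t)|j_t\,dt$. By change of variables,
$$\int_O(f_0-m_*)\le CK\kappa,\qquad (Y_t)_\#(1_{\{\zeta\ge t\}}m_*\,dz)\le u_t1_{\overline O}\,dz. \tag{11}$$

**Coupling.** By (8), there is a coupling $\mathbb P_0(dz,dz')$ of $f_0$ and $\omega_0$ with $\int\min(2,|z-z'|)\,d\mathbb P_0\le C\theta$. Set
$$\mathbb P=\frac{m_*(z)}{f_0(z)}\,1_O(z)\,1_{\mathcal G}(z')\,\mathbb P_0 .$$
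Since $\mathcal G\subset\mathcal K$ is at positive distance from $O^c$, (11) shows that $\mathbb P$ has mass at least $\int_{\mathcal G}\omega_0-CK\theta$.

Consider $\gamma(t)=Y_t(z)$ and $\gamma'(t)=\Phi_t(z')$ on $[0,\zeta(z)]$. By (11) and (F2), their time marginals are at most $2K\,dz$. We have $\operatorname{def}(\gamma')=0$, while
$$\int\operatorname{def}(\gamma)\,d\mathbb P\le\int_0^T\!\!\int_O\big(|J|+|\nabla U-\nabla U_\sigma|\,u\big)\,dz\,dt\le CK\kappa .$$

Apply Proposition 6 with $\alpha=CK\theta$ and $\delta=\theta^{1/2}$. It gives a set $\Gamma$ of pairs on which $|\gamma-\gamma'|\le\theta^{1/4}$ up to time $\zeta$, with
$$\mathbb P(\Gamma)\ge\int_{\mathcal G}\omega_0-e,\qquad e=CK|\log\theta|^{-2s}.$$
Since $\gamma'$ stays in $\mathcal K$ and $\theta$ is small, on $\Gamma$ the curve $\gamma$ never reaches $\partial O$. Thus $\zeta=T$ on $\Gamma$.

**Conclusion.** Let $\nu_t$ and $\nu_t'$ be the images of $\mathbb P|_\Gamma$ under $\gamma(t)$ and $\gamma'(t)$. Then $\nu_t\le f_t+\kappa1_O$ and $\nu_t'\le(\Phi_t)_\#(1_{\mathcal G}\omega_0)$. Comparing masses gives
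$$\|f_t-\nu_t\|_1\le\int_{\mathcal G^c}\omega_0+e+2\kappa|O|,\qquad\|(\Phi_t)_\#(1_{\mathcal G}\omega_0)-\nu_t'\|_1\le e .$$
Also $d_r(\nu_t,\nu_t')\le\theta^{1/4}/r=\theta^{1/8}$, and $d_r(\widetilde W\rho_t,f_t)\le C\kappa/r\le C\theta^{7/8}$. Adding these four estimates proves the theorem. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Take any sequence $\varepsilon\to0$ and any $\beta\in(0,1/2)$. By (1), there is $K\geq 1$ such that $\min(\rho_0^\varepsilon,K(2\pi\varepsilon)^n)$ has trace at least $1-\beta$ for small $\varepsilon$. Normalize this operator to a state $\hat\rho_0^\varepsilon$. Then
$$\hat\rho_0^\varepsilon\le2K(2\pi\varepsilon)^n,\qquad\hat\rho_0^\varepsilon\le2\rho_0^\varepsilon,\qquad\|\hat\rho_t^\varepsilon-\rho_t^\varepsilon\|_{\rm tr}\le2\beta\quad\text{for all }t .$$
The densities $\widetilde W\hat\rho_0^\varepsilon$ are tight. Along a subsequence they converge weakly to a probability density $\omega_0\le2K$ with $\|\omega_0-\mu_0\|_{TV}\le2\beta$. Since $\beta$ is arbitrary, $\mu_0$ is absolutely continuous.

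Choose $\mathcal K$ so that $\mu_0(\mathcal G^c)\le\beta$, and apply Theorem 1 to $\hat\rho_0^\varepsilon$ and $\omega_0$. Along the subsequence,
$$\limsup_{\varepsilon\to0}\ \sup_{t\le T}d(\widetilde W\rho_t^\varepsilon,(\Phi_t)_\#\mu_0)\le10\beta .$$
The sequence and $\beta$ were arbitrary, so the corollary follows. ∎

**Proof of Corollary 3.** The first statement follows from the second by approximating $\omega_0$ in $L^1$. So let $\omega_0$ be Lipschitz with compact support, and let $L=|\log\varepsilon|$.

By Lemma 5, $\omega_t=\omega_0\circ\iota\Phi_t\iota$, and for $t\le T$ these functions are supported in one compact set. Let $y\in\mathbb R^{2n}$ be small. Apply Proposition 6 to the curves $\Phi_t(\iota z)$ and $\Phi_t(\iota(z+y))$, with $\mathbb P$ the Lebesgue measure on a compact neighbourhood of that set. Here the force is cut off as in Section 5, $\alpha=C|y|$ and $\delta=|y|^{1/2}$. We obtain
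$$\|\omega_t(\cdot+y)-\omega_t\|_1\le C\big|\log|y|\big|^{-2s}. \tag{12}$$

Theorem 1 applies with $\theta=C\kappa$ and no tail term. The function $\varphi=\omega_t*G_{r^2}$ is bounded and has Lipschitz constant at most $C/r$. By (12),
$$\|\varphi-\omega_t\|_1+\|\omega_t*G_\varepsilon-\omega_t\|_1\le CL^{-2s}. \tag{13}$$
Test the conclusion of Theorem 1 against $\varphi$. Since $\widetilde W\rho_t$ and $\omega_t$ are uniformly bounded, (13) yields
$$\int\omega_t\,\widetilde W\rho_t\ge\|\omega_0\|_2^2-CL^{-2s}.$$
Both $\|W\rho_t\|_2=\|W\rho_0\|_2$ and $\|\omega_t*G_\varepsilon\|_2$ are at most $\|\omega_0\|_2$. Hence
$$\|W\rho_t-\omega_t*G_\varepsilon\|_2^2\le2\|\omega_0\|_2^2-2\int\omega_t\,\widetilde W\rho_t\le CL^{-2s}.$$
With (13), this proves the $L^2$ estimate. It also shows that $D=\rho_t-\mathrm{Op}(\omega_t)$ satisfies $\|D\|_{HS}\le C\varepsilon^{n/2}L^{-s}$.

We have $\operatorname{tr}D=0$ and $D\le\rho_t$. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $\rho_0$. The min–max principle gives, for every $m$,
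$$\tfrac12\|D\|_{\rm tr}=\operatorname{tr}D_+\le\sqrt m\,\|D\|_{HS}+\sum_{j>m}\lambda_j .$$
Let $\Pi$ be the spectral projector of $-\varepsilon^2\Delta+|x|^2$ onto $[0,E]$, with $E$ large and fixed. Its rank $m$ is at most $C\varepsilon^{-n}$. In the coherent states centred on $\operatorname{supp}\omega_0$, this oscillator has bounded mean and variance $O(\varepsilon)$. By Chebyshev's inequality,
$$\sum_{j>m}\lambda_j\le\operatorname{tr}\big(\rho_0(1-\Pi)\big)\le C\varepsilon.$$
Thus $\|D\|_{\rm tr}\le CL^{-s}$. ∎

## 7. Optimality

We construct a chaotic potential well in the plane. In two dimensions, shrinking the well speeds up its dynamics without changing the total variation of its Hessian.

### 7.1 A well with positive entropy

On $\mathbb R^2$, let
$$V_0(x)=\tfrac12(1-|x|^2)_++\tfrac12\sum_{i=1}^2(|x_i|-10)_+^2,\qquad V=\min(V_0,1)-1 .$$
Then $V$ is Lipschitz and supported in $B_{17}$, and $\nabla V\in BV$. Let
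$$h=|p|^2/2+V_0,\qquad\Sigma=\{1/32\le h\le1/8\}.$$
On $\Sigma$ we have $|p|\le1/2$, and $v=\sqrt{2h}$ lies in $[1/4,1/2]$.

Discard the null set of orbits tangent to the unit circle. The remaining orbits define a piecewise explicit flow $\Psi_t$ on $\Sigma$. It preserves volume, since the field is divergence free on each side of $\{|x|=1\}$ and has continuous normal component there. By (F3), it is the regular flow of $V$.

**Lemma 8.** The map $\Psi_1$ has positive Kolmogorov–Sinai entropy for the normalized volume on $\Sigma$.

*Proof.* Outside the unit disc the two coordinates move independently. Each reflection at a wall takes time $\pi$. The period of coordinate $i$ is $40/v_i+2\pi$, where $v_i$ is its speed between the walls. For a.e. orbit the two periods are rationally independent, so the orbit meets the disc in both time directions.

Thus $\Psi$ is the suspension, with integrable return time, of the return map $\mathsf T$ to $\Sigma\cap\{|x|=1,\ x\cdot p<0\}$. By Abramov's formula [1], the entropy of $\Psi_1$ is that of $\mathsf T$ divided by the mean return time.

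Write $p=ve$ with $e=(\cos\phi,\sin\phi)$. Let $b=x\wedge e\in(-1,1)$ be the impact parameter, which is the same on entering and on leaving the disc. The invariant measure of $\mathsf T$ is $v^2\,dv\,db\,d\phi$.

*Passage through the disc.* There $\ddot x=x$. In complex notation, $x(t)=Ae^t+Be^{-t}$ with $A,B=(x_{\rm in}\pm p_{\rm in})/2$. The orbit leaves when $e^t=|B|/|A|$, and then
$$p_{\rm out}=-\frac{AB}{|AB|}\,\overline{p_{\rm in}}.$$
Write $x_{\rm in}=-e^{i(\phi-\alpha)}$ with $|\alpha|<\pi/2$, so that $b=-\sin\alpha$. The deflection angle is
$$\Theta=\pi-2\alpha+\arg(1-v^2e^{2i\alpha}).$$
It equals $2\pi,\pi,0$ at $\alpha=-\pi/2,0,\pi/2$, and
$$\frac{d\Theta}{d\alpha}\le-2+\frac{2v^2}{1-v^2}\le-1 .$$
Consequently, if $b$ and $b'$ have the same sign, then
$$|b-b'|\le\operatorname{dist}_{\mathbb R/2\pi\mathbb Z}\big(\Theta(b),\Theta(b')\big). \tag{14}$$

*Flight between passages.* Suppose the particle leaves the disc at $x^0$ in direction $e$, and that coordinate $i$ is reflected $|m_i|$ times before the particle returns. Give $m_i$ the sign of $e_i$. Then $m\ne0$ and $m\cdot e>0$. At the return time $t$,
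$$(-1)^{m_i}x_i=x_i^0+ve_i(t-\pi|m_i|)-20m_i,\qquad(-1)^{m_i}p_i=ve_i .$$
The next impact parameter $b^+$ therefore satisfies
$$(-1)^{m_1+m_2}b^+=b-Q_m(\phi),\qquad Q_m=20\,m\wedge e+\pi v(|m_1|-|m_2|)e_1e_2. \tag{15}$$
Since $|Q_m|\le2$, the direction $e$ lies in the arc where $m\cdot e>0$ and $20|m\wedge e|\le3|m|$. On this arc,
$$Q_m'\ge20\,m\cdot e-\tfrac\pi2|m|\ge10. \tag{16}$$

*Coding.* Assign to each passage the symbol $(\operatorname{sign}b,m)$. Since $|m|$ is bounded by the return time, it is integrable. Hence this countable partition has finite entropy.

Take two orbits with the same $v$ and the same symbols at the passages $|k|\le j$. Let $\beta_k=|b_k-b_k'|$, and let $\vartheta_k$ be the angle between their outgoing directions at passage $k$. This is also the angle between their incoming directions at passage $k+1$. By (14)–(16),
$$\beta_k\le\vartheta_{k-1}+\vartheta_k,\qquad10\vartheta_k\le\beta_k+\beta_{k+1}.$$
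Thus $8\beta_k\le\beta_{k-1}+\beta_{k+1}$ for $|k|<j$, and so $\beta_0\le2\cdot4^{-j}$.

Each cylinder of length $2j+1$ therefore has measure at most $C4^{-j}$. The partition into these cylinders has entropy at least $j\log4-C$, so $\mathsf T$ has entropy at least $\log2$. ∎

For $i=1,2$, let $g^i=1_\Sigma\,(p_i+\frac12)\ge0$ and $g_t^i=g^i\circ\Psi_t$, extended by zero outside $\Sigma$.

**Lemma 9.** There are $c_0>0$ and $C_0\ge1$ with the following property. For every small $\varepsilon$, there are $i\in\{1,2\}$ and $t\in[0,C_0|\log\varepsilon|]$ such that
$$\|g_t^i*G_\varepsilon\|_2\le\|g^i\|_2-c_0 .$$

*Proof.* Suppose not. Then there are $\varepsilon_j\to0$ such that, with $L_j=|\log\varepsilon_j|$,
$$\|g^i_t*G_{\varepsilon_j}\|_2>\|g^i\|_2-1/j\qquad\text{for }i=1,2\text{ and }0\le t\le jL_j.$$
Since $0\le\widehat G_\varepsilon\le1$, Plancherel's theorem gives $\|g-g*G_\varepsilon\|_2^2\le\|g\|_2^2-\|g*G_\varepsilon\|_2^2$. So $g_t^i-g_t^i*G_{\varepsilon_j}\to0$ in $L^2$, uniformly over these $t$. Also $|\nabla(g_t^i*G_{\varepsilon_j})|\le C\varepsilon_j^{-1/2}$.

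Let $\mathcal Q_j$ be the partition of $\Sigma$ by grid cubes of side $\varepsilon_j$. Let $\mathcal A$ be the set of real $g\in L^2(\Sigma)$ such that
$$\sup_{0\le t\le ML_j}\operatorname{dist}_{L^2}\big(g\circ\Psi_t,L^2(\mathcal Q_j)\big)\to0\qquad\text{for every }M .$$
We have just shown that $g^1,g^2\in\mathcal A$.

The set $\mathcal A$ is a closed subspace, contains the constants, and is stable under $g\mapsto|g|$. Hence $\mathcal A=L^2(\mathcal F)$ for a $\sigma$-algebra $\mathcal F$. It is also stable under composition with $\Psi_t$, $t\ge0$. So $p\circ\Psi_t$ is $\mathcal F$-measurable for all rational $t\ge0$.

These countably many functions separate the points of a set of full measure. Indeed, inside the disc $\ddot p=p$ and $x=\dot p$, whereas outside it $\ddot p_i\in\{0,-p_i\}$ a.e. The momentum path therefore identifies a passage through the disc, and with it the position. It follows that $\mathcal A=L^2(\Sigma)$.

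Let $\mathcal P$ be any finite partition of $\Sigma$. Its indicator functions lie in $\mathcal A$, so the conditional entropies $H(\Psi_k^{-1}\mathcal P\mid\mathcal Q_j)$ tend to zero uniformly for $0\le k\le ML_j$. With $m=\lfloor ML_j\rfloor$,
$$m\,h_{KS}(\Psi_1,\mathcal P)\le H\Big(\bigvee_{k<m}\Psi_k^{-1}\mathcal P\Big)\le H(\mathcal Q_j)+o(m)\le4L_j+C+o(m).$$
Thus $h_{KS}(\Psi_1,\mathcal P)\le4/M$ for every $M$ and every $\mathcal P$. This contradicts Lemma 8. ∎

### 7.2 The quantum lower bound

**Lemma 10.** Let $n=2$, let $K_0$ be large and let $\varepsilon$ be small. Put $L=|\log\varepsilon|$. Take $a\in[1/L,1]$ and $|x_0|\le1$, and set $\ell=a/(C_0L)$. Suppose that $U$ is bounded, $\nabla U\in BV_{\rm loc}$, and
$$U=a^2V\big((x-x_0)/\ell\big)\quad\text{on }B(x_0,20\ell).$$
Then $\mathrm{Err}_\varepsilon(U)\ge ca^5L^{-2}$. The constant $c>0$ and the thresholds for $K_0$ and $\varepsilon$ are absolute.

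*Proof.* **Rescaling.** Substitute $x=x_0+\ell x'$, $p=ap'$ and $t=\ell t'/a$. The Planck constant becomes $\hbar=\varepsilon/(a\ell)\le C_0\varepsilon L^3$, and the potential equals $V$ on $B_{20}$. We work in these variables and drop the primes.

The original Husimi function becomes $u_t=W\rho_t*G'$, where $W$ now refers to $\hbar$ and
$$G'\propto\exp\big(-(\ell^2|x|^2+a^2|p|^2)/\varepsilon\big).$$
This probability density is the Wigner function of a Gaussian pure state. It has first moment $O(\varepsilon^{1/3})$, and $0\le\widehat{G'}\le\widehat G_\varepsilon$. The proof of (8), with $G'$ in place of the standard Gaussian, gives $d(f_t,u_t)\le C\hbar^{1/5}$.

**The state.** Take $i$ and $t_*\le C_0L$ from Lemma 9, and write $g=g^i$. Prescribe $\rho_{t_*}$ to be the mixture of the translates of this Gaussian state with weight $g/\|g\|_1$, and evolve it backwards. Then
$$W\rho_{t_*}=\frac{g*G'}{\|g\|_1},\qquad\rho_0\le C\hbar^2,\qquad u_0\le C,\qquad\|W\rho_0\|_2\le\frac{\|g\|_2}{\|g\|_1}. \tag{17}$$

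**Localization.** Fix a small $\lambda>0$. Let $0\le\xi\le1$ be a smooth function equal to $1$ on the $\lambda$-neighbourhood of $[1/32,1/8]$ and supported in its $2\lambda$-neighbourhood. Set
$$\varphi=\xi\big(|p|^2/2+V_0*\chi_\sigma^2\big),$$
with $\sigma$ defined from $\hbar$ as in Section 4.

For small $\varepsilon$, this function equals $1$ on $\Sigma$ and is supported in a fixed compact subset of $\{V_0<1\}\times\mathbb R^2$. It satisfies $|\nabla\varphi|\le C_\lambda$ and $\mathbf b_\sigma\cdot\nabla\varphi=0$. By (9),
$$\Big|\frac d{dt}\int\varphi f_t\Big|\le C_\lambda\hbar^{1/5}.$$
Since $\int\varphi\,u_{t_*}\ge1-C_\lambda\varepsilon^{1/3}$ and $t_*\le C_0L$, it follows that
$$\int(1-\varphi)u_0\le C_\lambda\varepsilon^{1/6}. \tag{18}$$
As $u_0\le C$, letting $\varepsilon\to0$ and then $\lambda\to0$ gives $\int_{\Sigma^c}u_0=o(1)$. This is uniform in $a$, $x_0$ and $U$.

**The discrepancy.** Let $\psi(p)=\min(1,(p_i+\frac12)_+)$, which equals $g$ on $\Sigma$. Then
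$$\int\psi\,u_{t_*}=\frac{\|g\|_2^2}{\|g\|_1}+o(1).$$
On the other hand, by (17), Lemma 9 and the inequality $\widehat{G'}\le\widehat G_\varepsilon$,
$$\int(\psi\circ\Phi_{t_*})\,u_0=\int(g_{t_*}*G')\,W\rho_0+o(1)\le\frac{(\|g\|_2-c_0)\|g\|_2}{\|g\|_1}+o(1).$$
The two integrals therefore differ by at least an absolute positive constant.

**Normalization.** Return to the original variables. The time is $t=\ell t_*/a\le1$, and $a\psi(p/a)$ is an admissible test function for $d$. So the linear functional
$$\mathcal E(\rho_0)=\int a\psi(p/a)\,\big(\widetilde W\rho_t-(\Phi_t)_\#\widetilde W\rho_0\big)$$
is at least $ca$ on our state.

Let $w=(a\ell)^2$, so that $w\rho_0\le C\varepsilon^2$. Let $\rho^\flat=\mathrm{Op}(1_{B_1}/|B_1|)$ and $\rho^\sharp=w\rho_0+(1-w)\rho^\flat$. Both states are at most $C\varepsilon^2$. By (18), both have Husimi mass $O(\varepsilon^{1/6})$ outside $\{|z|\le3\}$. So both are allowed in the definition of $\mathrm{Err}_\varepsilon$. Since
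$$\mathcal E(\rho^\sharp)-(1-w)\mathcal E(\rho^\flat)=w\,\mathcal E(\rho_0),$$
one of them has $|\mathcal E|\ge caw/2=c'a^5L^{-2}$. ∎

### 7.3 Proof of Theorem 4

For $U\in\mathcal U$, energy conservation keeps the trajectories from $\{|z|\le4\}$, up to time $1$, in a compact set depending only on $\Lambda$. Theorem 1 with $\omega_0=\widetilde W\rho_0$ gives the upper bound in (a).

For the lower bounds, first let $n=2$. The well $a^2V((x-x_0)/\ell)$ has sup norm $a^2$ and Hessian of total variation $a^2|D^2V|(\mathbb R^2)$. Its Lipschitz constant is at most $Ca^2/\ell=CC_0aL$.

For (a), use one well with $a=1$ in Lemma 10.

For (b) and (c), let $U$ be a sum of wells with centres $x_k=(2^{-k},0)$ and parameters $a_k\le2^{-k}$ and $\varepsilon_k\to0$. Take $\varepsilon_k$ so small that $20\ell_k<2^{-k-2}$. The balls $B(x_k,20\ell_k)$ are then disjoint, and $U\in\mathcal U$.

- For (b), take $a_k=2^{-k}$. Require also that $|\log\varepsilon_k|\ge2^k$ and $\beta(\varepsilon_k)\le ca_k^5$.
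- For (c), take $a_k=1/|\log\varepsilon_k|$. The wells then have uniformly bounded Lipschitz constants, so $U$ is Lipschitz.

In both cases Lemma 10 gives the claim at $\varepsilon=\varepsilon_k$.

For $n>2$, let $U$ be independent of $x_3,\dots,x_n$, and tensor the states with $\mathrm{Op}(1_{B_1}/|B_1|)$ in the remaining variables. Both dynamics factorize, and the same test functions give the same errors. ∎
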